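\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\1}{\mathbf{1}}
\newcommand{\xx}{\mathbf{x}}\newcommand{\vv}{\mathbf{v}}\newcommand{\ba}{\mathbf{a}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
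\newcommand{\fp}{\mathfrak{p}}\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\Nloc}{N_{\mathrm{loc}}}
\DeclareMathOperator{\Nm}{N}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{Rational points in fibrations degenerating over quadratic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the everywhere locally soluble fibres in a family of varieties over $\PP^1_\QQ$. We show that the upper bound of Loughran and Smeets is sharp when the degenerate fibres lie over any number of rational points and one quadratic point. A second quadratic point is allowed if both quadratic fibres split over quadratic extensions. This answers Serre's question for conic bundles with two quadratic and arbitrarily many rational degenerate fibres, and we show that the Brauer--Manin obstruction controls weak approximation on these surfaces. The proofs combine additive combinatorics with the half-dimensional sieve.
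\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Counting soluble fibres}
Throughout, $V$ is a smooth projective variety over $\QQ$ and $\pi:V\to\PP^1$ is a morphism with geometrically integral generic fibre. Write $N(\pi,B)$ for the number of $x\in\PP^1(\QQ)$ of naive height at most $B$ whose fibre has a rational point, and $\Nloc(\pi,B)$ for the number whose fibre is everywhere locally soluble. Extending a theorem of Serre \cite{Ser90} on conics, Loughran and Smeets \cite[Thm.~1.2]{LS16} proved
\begin{equation}\label{eq:LS}
\Nloc(\pi,B)\ll \frac{B^2}{(\log B)^{\Delta(\pi)}}.
\end{equation}
(See \S\ref{sec:notation} for the terminology.) This is conjectured to be the true order of magnitude under the following hypothesis.
\begin{itemize}
\item[$(*)$] Every fibre has an irreducible component of multiplicity $1$, and some smooth fibre over a rational point is everywhere locally soluble.
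\end{itemize}
Loughran and Matthiesen \cite[Thm.~1.1]{LM} proved the conjecture when all non-pseudo-split fibres lie over rational points. Sofos \cite{Sof16} proved it for conic bundles with at most three geometric degenerate fibres; see \cite{Sof26} for Serre's problem over bases of large dimension. Our main result allows quadratic points alongside any number of rational ones.

\begin{theorem}\label{thm:main}
Assume $(*)$. Suppose that the non-pseudo-split fibres of $\pi$ lie over rational points, with the possible exception of either
\begin{enumerate}
\item[(i)] one fibre over a closed point of degree $2$, or
\item[(ii)] two fibres over closed points of degree $2$, each of which becomes split over a quadratic extension of its residue field.
\end{enumerate}
Then
$$\Nloc(\pi,B)\asymp\frac{B^2}{(\log B)^{\Delta(\pi)}}.$$
\end{theorem}

No condition is placed on the geometry of the smooth fibres or on the splitting fields over the rational points, and the quadratic fields may be real or imaginary. A degenerate fibre of a conic bundle is a pair of lines, so the extra condition in (ii) always holds for it. Conics satisfy the Hasse principle, and we obtain new cases of the question raised in \cite{Ser90}.

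\begin{corollary}\label{cor:conic}
Let $\pi:V\to\PP^1$ be a non-singular conic bundle whose non-split fibres lie over rational points and at most two closed points of degree $2$. If some smooth fibre has a rational point, then $N(\pi,B)\asymp B^2/(\log B)^{\Delta(\pi)}$.
\end{corollary}

\begin{example}
Let $Q_1,Q_2\in\QQ[t]$ be distinct monic irreducible quadratics, and let $a\in\QQ^*$ be a non-square in both of their root fields. Let $e_1,\dots,e_{2m}\in\QQ$ be distinct. The conic bundle
$$u^2-av^2=Q_1(t)Q_2(t)(t-e_1)\cdots(t-e_{2m})$$
has a soluble smooth fibre at infinity, so $N(\pi,B)\asymp B^2/(\log B)^{m+1}$.
\end{example}

\subsection{The Brauer--Manin obstruction}
To our knowledge, even the Zariski density of rational points is new for general surfaces as in Corollary~\ref{cor:conic}. The method gives more.

\begin{theorem}\label{thm:BM}
Let $\pi:V\to\PP^1$ be a non-singular conic bundle over $\QQ$ whose non-split fibres lie over rational points and at most two closed points of degree $2$. Then $V(\QQ)$ is dense in $V(\mathbf{A}_\QQ)^{\Br}$.
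\end{theorem}

When all degenerate fibres are rational this is due to Browning, Matthiesen and Skorobogatov \cite{BMS}. The closest earlier result is that of Achenjang and Woo \cite{AW}, who allow one further fibre over an imaginary quadratic point. They deduce it from an asymptotic formula for simultaneous prime values of linear forms and one definite quadratic form.

\subsection{Frobenian conditions on linear and quadratic forms}
Both theorems come from the following analytic statement. Let $r_0\in\{1,2\}$, let $K_1,\dots,K_{r_0}$ be quadratic fields, and let $K_i=\QQ$ for $r_0<i\le r$. For each $i$ let $L_i/K_i$ be a finite Galois extension, and let $C_i\subset\Gal(L_i/K_i)$ be a union of conjugacy classes containing the identity. Let $\cP_i$ be the set of unramified primes of $K_i$ with Frobenius in $C_i$, and $\delta_i$ its density.

\begin{theorem}\label{thm:analytic}
Let $\lambda_i\in\OO_{K_i}[x_0,x_1]$ be linear forms such that $\cF=\prod_i\Nm_{K_i/\QQ}\lambda_i$ is separable and has no fixed prime divisor. Let $M$ be a positive integer such that the maximal abelian subextension of each $L_i/K_i$ has conductor dividing $M\infty$. Let $\ba\in\ZZ^2$ satisfy $\lambda_i(\ba)\equiv1\bmod M$ for all $i$. Let $\fK\subset\RR^2$ be a non-empty bounded open set on which every $\lambda_i$ is positive under every real embedding. If $r_0=2$, assume that each of $C_1$ and $C_2$ contains a subgroup of index $2$.

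Then the number of $\xx\in B\fK\cap(\ba+M\ZZ^2)$ such that, for each $i$, all prime factors of $\lambda_i(\xx)$ lie in $\cP_i$ is
$$\gg B^2\prod_{i=1}^r(\log B)^{\delta_i-1}\qquad(B\to\infty).$$
\end{theorem}

\begin{remark}
We do not prove the full conjecture. Points of degree at least $3$, three or more quadratic points, and two quadratic points with arbitrary splitting fields are not covered. The last two restrictions come from the exponent $1/2$ in Proposition~\ref{prop:key}, which is only just large enough for the numerical inequality \eqref{eq:numerical}.
\end{remark}

\subsection{Methodology and structure of the paper}
In \S\ref{sec:weights} we construct weights supported on ideals with the required prime factors, together with sieve models for them. In \S\ref{sec:gowers} we show that over $\QQ$ the weight and its model are close in every Gowers norm. This follows Leng's treatment of the von Mangoldt function \cite{Leng} and rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

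The central step is \S\ref{sec:corr}. There we show that the conditions at one quadratic form and at all the linear forms together have level of distribution $B^{1/2-\eta}$ with respect to a second quadratic form. Multiplication in a quadratic ring was used to reach Gowers norms by Frantzikinakis and Host \cite{FH}, and by Green and Sawhney \cite{GS}, on whose work \cite{AW} builds. Here a short dilation argument replaces the concatenation theorems used in \cite{GS,AW}.

In \S\ref{sec:sieve} we prove Theorem~\ref{thm:analytic} by sieving each quadratic form against the other. This is in the spirit of the switching argument of Iwaniec \cite{Iw72} and the vector sieve of Br\"udern and Fouvry \cite{BF}. The geometric theorems are deduced in \S\ref{sec:geometry}, using the detectors of \cite[\S6]{LM}.

\subsection{Notation and terminology}\label{sec:notation}
For a closed point $\theta\in\PP^1$, the absolute Galois group of $\kappa(\theta)$ permutes the geometric components of multiplicity $1$ of $\pi^{-1}(\theta)$. The fibre is \emph{split} if the whole group fixes one of them. Let $\delta_\theta$ be the proportion of group elements having a fixed component. The fibre is \emph{pseudo-split} if $\delta_\theta=1$, and $\Delta(\pi)=\sum_\theta(1-\delta_\theta)$.

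Functions on ideals are evaluated at elements through the ideals they generate. We write $*$ for Dirichlet convolution, $\tau$ for the divisor function, $D(\fn)$ for the least positive integer in $\fn$, and
$$\langle a\rangle=\sum_{\fn}a(\fn)/\Nm\fn.$$
We use without comment that the moments of $\tau$ over a box of side $X$ in the integers of a field of degree at most $2$ are $(\log X)^{O(1)}$. For $f$ supported on integers of size $O(B)$, the Gowers norm is normalised by
$$\|f\|_{U^k}^{2^k}=B^{-k-1}\sum_{n,h_1,\dots,h_k}\ \prod_{\omega\in\{0,1\}^k}\mathcal{C}^{|\omega|}f(n+\omega\cdot h),$$
where $\mathcal{C}$ is complex conjugation. Finally $A_0=(e^\gamma/\pi)^{1/2}$, where $\gamma$ is Euler's constant.

\section{Frobenian weights}\label{sec:weights}

\subsection{Set-up}
In this section $K,L,\cP,\delta$ stand for one of the $K_i,L_i,\cP_i,\delta_i$. Put $d=[K:\QQ]$ and $\OO=\OO_K$. Replacing $L$ by its compositum with the ray class field of modulus $M\infty$, we may assume that this ray class field is the maximal abelian subextension of $L/K$. Let $h$ be its degree, and let $\cR$ be the set of integral ideals in the trivial ray class. Primes not dividing $M$ which split completely in $L$ lie in $\cP\cap\cR$.

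Fix a small $\eta>0$, to be chosen in \S\ref{sec:sieve}, and then $c_0\in(0,1/20)$, to be chosen in \S\ref{sec:corr}. Put
$$y=e^{(\log B)^{c_0}},\qquad z=e^{(\log B)^{1/10}},\qquad Z=e^{3(\log B)^{1/5}},\qquad \Upsilon=e^{(\log B)^{1/3}}.$$
An ideal is \emph{rough} if its norm has no prime factor below $z$. By Mertens' theorem the rough ideals have density $\varrho_z\sim e^{-\gamma}/\log z$.

\begin{lemma}\label{lem:harmonic}
Let $\cP'$ be the set of primes with Frobenius in a given union of conjugacy classes of $\Gal(L/K)$, of density $\delta'$. There is a constant $C$ such that, uniformly for $u\ge C$ and $v\ge u^C$,
$$\sum_{\fm}\frac1{\Nm\fm}\asymp\Big(\frac{\log v}{\log u}\Big)^{\delta'}.$$
Here $\fm$ runs over the ideals in $\cR$ of squarefree norm at most $v$ whose prime factors lie in $\cP'$ and have norm greater than $u$. The estimate remains true if primes with norm in $(y,y^2]$ are excluded. The upper bound does not need $\fm\in\cR$.
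\end{lemma}

\begin{proof}
The upper bound follows on comparing with an Euler product. For the lower bound put $v_1=v^{1/C_1}$, and for a ray class character $\chi$ let
$$E_\chi=\prod_{u<p\le v_1}\Big(1+\frac1p\sum_{\fp\in\cP',\,\Nm\fp=p}\chi(\fp)\Big).$$
By Chebotarev's theorem $|E_\chi|\asymp(\log v_1/\log u)^{m_\chi}$, where $m_\chi$ is the real part of the mean of $\chi\1_{\cP'}$. Either $\chi$ is trivial on $\cP'$ and $E_\chi=E_1$, or $m_\chi<\delta'$. So if $C/C_1$ is large, the ideals in $\cR$ contribute $h^{-1}\sum_\chi E_\chi\ge E_1/2h$ to the expansion of $E_1$. The same expansion weighted by $\log\Nm\fm$ is $O(E_1\log v_1)$, so the terms with $\Nm\fm>v$ contribute $O(E_1/C_1)$. Now take $C_1$ large and then $C$ large. Omitting $(y,y^2]$ changes each $|E_\chi|$ by a bounded factor.
\end{proof}

We define three sets of ideals.
\begin{itemize}
\item $\cQ$ consists of the primes of prime norm in $(y,y^2]$ which split completely in $L$.
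\item $\cM'$ consists of the ideals in $\cR$ of squarefree norm at most $\sqrt z$ whose prime factors lie in $\cP$ and have norm outside $(y,y^2]$.
\item $\cA$ consists of the rough ideals in $\cR$ with norm in $[B^{d/2},B^{2d/3}]$ whose prime factors lie in $\cP$.
\end{itemize}
Put $\cM=\cQ\cM'$, so that $\1_\cM=\1_\cQ*\1_{\cM'}$ and the elements of $\cM$ have squarefree norm below $z$. We have $\langle\1_\cQ\rangle\asymp1$. Multiplying the ideals of Lemma~\ref{lem:harmonic}, with $(u,v)=(z,B^{1/20})$, by completely split primes with norm in $[B^{d/2},B^{3d/5}]$ shows that $\langle\1_\cA\rangle\gg(\log B/\log z)^\delta$.

Let $\vartheta(\fp)=[L:K]\log\Nm\fp$ if $\Nm\fp$ is a prime exceeding $B^{\eta/4}$ and $\fp$ splits completely in $L$, and let $\vartheta$ vanish elsewhere. Let $\vartheta_0$ be its restriction to norms at most $B^{\eta/2}$. Put
$$b=\frac12\Big(\vartheta+\frac{4}{\eta\log B}\,\vartheta_0*\vartheta\Big),\qquad b^\sharp=\frac h{\varrho_z}\1_{\text{rough}}\1_\cR .$$
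The shape of $b$ imitates Selberg's symmetry formula and cancels any exceptional zero. Our weight and its model are
$$F=\frac{\1_\cM*\1_\cA*b}{\langle\1_\cA\rangle},\qquad F^\sharp=\1_\cM*b^\sharp .$$
Both are supported on $\cR$, and $F$ is supported on ideals whose prime factors all lie in $\cP$. In either convolution the factor from $\cM$ is determined by the ideal. An ideal of norm at most $B^3$ has $O(1)$ divisors in the support of $b$. On such ideals we therefore have
\begin{equation}\label{eq:sup}
b\ll\log B,\qquad F\ll(\log B)^{1-\delta}(\log z)^{\delta},\qquad F^\sharp\ll\log z .
\end{equation}

\begin{lemma}\label{lem:trunc}
There is a function $t^\sharp\ll\tau\log z$ such that $F^\sharp-1*t^\sharp\ll\tau^4/z$ on $\cR$. It is supported on ideals whose norm is at most $Z$ and has only prime factors below $z$.
\end{lemma}

\begin{proof}
Expand $\1_{\text{rough}}$ by M\"obius inversion and keep the terms with at most $\log z$ prime factors. This changes nothing at ideals with at most $\log z$ prime factors. At the other ideals $\tau^2\ge4^{\log z}$, and both functions are $O(\tau^2\log z)$.
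\end{proof}

\subsection{Equidistribution}
We normalise unitary Hecke characters $\chi$ to be trivial on the diagonal $\RR_{>0}$, and write $|\chi|$ for the size of the archimedean parameter. Put $\epsilon_\chi=1$ if $\chi$ comes from the ray class group of modulus $M\infty$, and $\epsilon_\chi=0$ otherwise.

\begin{lemma}\label{lem:SW}
Suppose that $|\chi|\le\Upsilon$, and that the modulus of $\chi$ has norm at most $\Upsilon$ and only involves primes above $p<z$. For $B^{9\eta/10}\le x\le B^3$, both $\sum_{\Nm\fn\le x}b(\fn)\chi(\fn)$ and $\sum_{\Nm\fn\le x}b^\sharp(\fn)\chi(\fn)$ equal
$$\epsilon_\chi x+O\big(xe^{-c\sqrt{\log B}}\big)\qquad\text{for some }c>0.$$
\end{lemma}

\begin{proof}
By class field theory, $\chi\circ\Nm_{L/K}$ is principal exactly when $\epsilon_\chi=1$. The prime number theorem for this character \cite[Thms.~5.13 and 5.35]{IK} gives, for $u\ge B^{\eta/4}$,
$$\sum_{\Nm\fp\le u}\vartheta(\fp)\chi(\fp)=\int_{B^{\eta/4}}^u(\epsilon_\chi-\epsilon'v^{\sigma-1})\,dv+O\big(ue^{-c\sqrt{\log B}}\big).$$
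Here $\epsilon'=1$ if the character is non-principal and has an exceptional real zero $\sigma$, and $\epsilon'=0$ otherwise. So the main term for $\vartheta$ at $x$ is $\epsilon_\chi x-\epsilon'x^\sigma/\sigma$. Since $\epsilon_\chi\epsilon'=0$, partial summation gives for $\vartheta_0*\vartheta$ the main term
$$\int_{B^{\eta/4}}^{B^{\eta/2}}(\epsilon_\chi-\epsilon'u^{\sigma-1})\Big(\epsilon_\chi\frac xu-\frac{\epsilon'}\sigma\Big(\frac xu\Big)^{\sigma}\Big)du=\frac{\eta\log B}{4}\Big(\epsilon_\chi x+\epsilon'\frac{x^\sigma}{\sigma}\Big).$$
The exceptional terms cancel in $b$.

Next, the convexity bound evaluates the sum of a primitive character over $\Nm\fn\le u$ with error $O(\Upsilon^{O(1)}u^{1-c})$. Brun's pure sieve, truncated at $\sqrt{\log B}$ prime factors and hence of level $B^{o(1)}$, then gives
\begin{equation}\label{eq:rough}
\sum_{\Nm\fn\le x,\ \fn\text{ rough}}\chi(\fn)=\1_{\chi\text{ principal}}\,\varrho_zx+O\big(xe^{-\sqrt{\log B}}\big).
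\end{equation}
This also holds for the twists of $\chi$ by ray class characters. Detecting $\cR$ with these gives the claim for $b^\sharp$.
\end{proof}

\begin{lemma}\label{lem:major}
Let $q\le\exp((\log B)^{1/4})$ have only prime factors below $z$, and let $P:\OO/q\OO\to\CC$ be $1$-bounded. Let $W$ be smooth, supported in a fixed compact subset of $(K\otimes\RR)^\times$, with $C^4$-norm at most $z$. Let $a$ be supported on rough ideals in $\cR$ of norm at most $z^2B^{d-\eta}$, with $\langle|a|\rangle\le z$. Then
$$\sum_{\nu\in\OO}W(\nu/B)P(\nu)\big(\1_\cM*a*b-\langle a\rangle F^\sharp\big)(\nu)\ll B^d\Upsilon^{-1/2}.$$
\end{lemma}

\begin{proof}
Fix $\fm\in\cM$, and a generator $\mu$ of $\fm$ of size $\asymp(\Nm\fm)^{1/d}$ at each archimedean place. For $\fn$ coprime to $q$ put
$$\Psi(\fn)=\sum_{(\nu)=\fn}W(\mu\nu/B)P(\mu\nu).$$
This comes from a smooth function on the id\`ele class group of modulus $q$. That group is the product of $\RR_{>0}$ and a compact Lie group of dimension $d-1$. Fourier expansion on the compact factor gives
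$$\Psi(\fn)=\sum_\chi\chi(\fn)\,c_\chi\big(\Nm(\fm\fn)/B^d\big).$$
The $c_\chi$ are supported in a fixed compact subset of $(0,\infty)$ and have $C^1$-norm $O(z(1+|\chi|)^{-3})$. For $R\ge1$ there are $O(q^dR)$ characters with $|\chi|\le R$.

Bound the terms with $|\chi|>\Upsilon$ trivially, and apply Lemma~\ref{lem:SW} and partial summation to the rest. If $\fa$ is in the support of $a$, then $\chi(\fa)=1$ whenever $\epsilon_\chi=1$. Hence
$$\sum_\fb b(\fb)\Psi(\fa\fb)=\frac{B^d}{\Nm(\fm\fa)}\Big(\sum_\chi\epsilon_\chi\int_0^\infty c_\chi+O(q^dz/\Upsilon)\Big).$$
The same formula holds with $b^\sharp$ in place of $b$ and $\fa=(1)$. Now sum over $\fa$ and $\fm$.
\end{proof}

\begin{lemma}\label{lem:landau}
Let $K'/K$ be a quadratic subextension of $L/K$. Let $\varpi$ be the indicator function of the ideals whose prime factors all split in $K'$. Uniformly for $B\le x\le B^2$,
$$\frac1x\sum_{\Nm\fn\le x}\varpi(\fn)b^\sharp(\fn)\sim2A_0\Big(\frac{\log z}{\log x}\Big)^{1/2}.$$
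\end{lemma}

\begin{proof}
We may ignore the primes dividing $M$. Let $\chi'$ be the character of $K'/K$ and let $\chi$ be a ray class character. The Dirichlet series of $\varpi\chi$ is $(L(s,\chi)L(s,\chi\chi'))^{1/2}$ times an Euler product which converges absolutely for $\operatorname{Re}s>1/2$. For $\chi\in\{1,\chi'\}$ we have $\varpi\chi=\varpi$, and the series is asymptotic to $C(s-1)^{-1/2}$ at $s=1$, for some $C>0$. The Selberg--Delange method \cite[Ch.~II.5]{Ten} gives
$$\sum_{\Nm\fn\le x}\varpi(\fn)\chi(\fn)=\1_{\chi\in\{1,\chi'\}}\frac{Cx}{\sqrt{\pi\log x}}+O\Big(\frac{x}{(\log x)^{3/2}}\Big).$$
Restrict to rough ideals by M\"obius inversion; divisors of norm above $\sqrt x$ are negligible by Rankin's trick. This costs $O(x(\log z/\log x)^{3/2})$. It multiplies the main term by $\prod(1-1/\Nm\fp)$, taken over the split primes above $p<z$. By Mertens' theorem this product is asymptotic to $C^{-1}e^{-\gamma/2}(\log z)^{-1/2}$. Summing over $\chi$ and dividing by $\varrho_z$ gives the result.
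\end{proof}

\section{Gowers uniformity}\label{sec:gowers}

\begin{proposition}\label{prop:gowers}
Let $K=\QQ$ and $k\ge2$, and let $W$ be smooth with compact support in $(0,\infty)$. Put $f(n)=W(n/B)(F-F^\sharp)(n)$. There is $c>0$, independent of $c_0$, such that $\|f\|_{U^k}\ll\exp(-(\log B)^c)$.
\end{proposition}

The proof uses only that $\cM$ is a set of integers in $\cR$ below $z$, and it is uniform in such sets. This explains the independence of $c_0$. We argue by contradiction along a sequence $B\to\infty$, and write $X\lessapprox Y$ for $X\le\exp((\log B)^{o(1)})Y$. Thus we suppose that $\|f\|_{U^k}\gtrapprox1$. Note that any quantity $\lessapprox1$ is $z^{o(1)}$.

\subsection{Nilsequences}
We use the conventions of \cite[\S2]{Leng}. Call a nilsequence $\psi(n)=\Psi(g(n)\Gamma)$ on $G/\Gamma$ \emph{tame} if its degree is bounded, $\dim G\le(\log B)^{o(1)}$, and its complexity and Lipschitz norm are $\lessapprox1$. Let $s$ be the step of $G$ and $G_{(s)}$ the last non-trivial term of its lower central series. Call $\psi$ \emph{vertical} if $\Psi$ has a $G_{(s)}$-frequency $\xi$ of size $\lessapprox1$.

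A real polynomial $\sum c_jn^j$ is \emph{major at scale $X$} if there is a positive integer $q\lessapprox1$ with $\|qc_j\|_{\RR/\ZZ}\lessapprox X^{-j}$ for all $j\ge1$. This property is unaffected by substitutions $n\mapsto n_0+mn$ with integers $n_0\ll X$ and $1\le m\ll1$.

A tame vertical $\psi$ is \emph{reducible at scale $X$} if there are $O(\dim G)$ horizontal characters $\chi_i$, of size $\lessapprox1$, with the following two properties. Each $\chi_i\circ g$ is major at scale $X$, and $\xi$ vanishes on all commutators $[w_1,\dots,w_s]$ of elements of $G'=\bigcap_i\ker\chi_i$.

We quote five results in this language.
\begin{enumerate}
\item[(N1)] If $f\lessapprox1$ is supported on $[1,O(B)]$ and $\|f\|_{U^k}\gtrapprox1$, then $|\sum f\psi|\gtrapprox B$ for a tame $\psi$ \cite[Thm.~1.2]{LSS}.
\item[(N2)] Up to any prescribed uniform error $\gtrapprox1$, a tame nilsequence is a sum of $\lessapprox1$ tame vertical nilsequences on the same nilmanifold \cite[App.~A]{Leng}.
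\item[(N3)] If $\psi$ is tame and vertical, $X\ge B^{1/5}$ and $|\sum_{n\le X}\psi(n)|\gtrapprox X$, then $\psi$ is reducible at scale $X$ \cite[Thm.~4]{Leng}.
\item[(N4)] If $\psi$ is reducible at scale $B$, then $g=g_{\rm sm}g'g_{\rm rat}$. Here $g'$ takes values in $G'$, the sequence $g_{\rm sm}$ is $(R,B)$-smooth, and $g_{\rm rat}$ is $R$-rational and periodic modulo $\Gamma$ with period at most $R$, for some $R\lessapprox1$ \cite[Lem.~A.1 and App.~B]{Leng}.
\item[(N5)] Let $0<\beta<1/2$ and $\epsilon\le\beta/2$. Suppose that a real polynomial of bounded degree lies modulo $1$ in an interval of length $\epsilon$ at $\beta Q$ integers in $[1,Q]$. Then either $Q\ll\beta^{-O(1)}$, or there is a positive integer $q\ll\beta^{-O(1)}$ such that its coefficients satisfy $\|qc_j\|_{\RR/\ZZ}\ll\epsilon\beta^{-O(1)}Q^{-j}$ for $j\ge1$ \cite[Lem.~4.5]{GT}.
\end{enumerate}

\begin{lemma}\label{lem:dilate}
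Let $\psi$ be tame and vertical, and let $QX\asymp B$ with $X\ge B^{1/4}$. Let $\psi'=1$, or else let $Q\ge B^{1/4}$ and $\psi'(n)=\psi(D_0n)$ for an integer $D_0$. Suppose that for $\gtrapprox Q$ integers $D\in[Q,2Q]$ we have
$$\Big|\sum_{n\in I_D}\psi(Dn)\overline{\psi'(n)}\Big|\gtrapprox X,$$
where $I_D\subset[1,O(X)]$ is a progression with bounded common difference. Then $\psi$ is reducible at scale $B$.
\end{lemma}

\begin{proof}
In the second case apply (N3) on $G\times G$, with frequency $(\xi,-\xi)$. We obtain horizontal characters $(\chi_i,\chi_i')$ for which $\chi_i(g(Dn))+\chi_i'(g(D_0n))$ is major at scale $X$. By pigeonholing we may assume that the characters and the multipliers $q$ do not depend on $D$. In the first case apply (N3) on $G$ and put $\chi_i'=0$.

If $c_j$ is the coefficient of $n^j$ in $\chi_i\circ g$, then
$$\|q(c_jD^j+c_j')\|_{\RR/\ZZ}\lessapprox X^{-j}$$
for $\gtrapprox Q$ values of $D$, with $c_j'$ independent of $D$. By (N5) there is $q'\lessapprox1$ with $\|q'c_j\|_{\RR/\ZZ}\lessapprox(QX)^{-j}$, unless $Q\lessapprox1$. If $Q\lessapprox1$ then $c_j'=0$, and $q'=qD^j$ gives the same bound. So each $\chi_i\circ g$ is major at scale $B$. Finally $\bigcap_i\ker\chi_i\times\{1\}$ lies in the joint kernel of the $(\chi_i,\chi_i')$, which gives the condition on commutators.
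\end{proof}

\subsection{Proof of Proposition \ref{prop:gowers}}
By (N1) we have $|\sum f\psi|\gtrapprox B$ for a tame $\psi$, of step $s\ge1$ say. By (N2) we may take $\psi$ vertical. We claim that $\psi$ is reducible at scale $B$.

Suppose first that $|\sum W(n/B)F(n)\psi(n)|\gtrapprox B$. The function $F$ is the convolution of $b$ with a bounded function supported on $[B^{1/2},zB^{2/3}]$. Split both variables dyadically, and separate them in $W$ by Mellin inversion. Cauchy--Schwarz then gives
$$\sum_{D,D_0\in[Q,2Q]}\Big|\sum_{X<n\le2X}\psi(Dn)\overline{\psi(D_0n)}\Big|\gtrapprox Q^2X$$
for some $Q,X\ge B^{1/4}$ with $QX\asymp B$. Fix a suitable $D_0$ and apply Lemma~\ref{lem:dilate}.

Otherwise $|\sum W(n/B)F^\sharp(n)\psi(n)|\gtrapprox B$. By Lemma~\ref{lem:trunc},
$$\sum_{D\le Z}\tau(D)\Big|\sum_{n:\ Dn\equiv1\bmod M}W(Dn/B)\psi(Dn)\Big|\gtrapprox B.$$
Remove $\tau(D)$ by Cauchy--Schwarz and $W$ by partial summation, and split $D$ dyadically. Lemma~\ref{lem:dilate} applies with $\psi'=1$. This proves the claim.

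Now apply (N4). Split the support of $f$ into $\lessapprox1$ progressions, of common difference $\lessapprox1$, on each of which $g_{\rm rat}\Gamma=g_1\Gamma$ is constant and $g_{\rm sm}$ is very close to a constant $g_0$. On such a progression $\psi(n)$ is very close to $\Psi(g_0g_1g''(n)\Gamma)$, where $g''=g_1^{-1}g'g_1$ takes values in the normal subgroup $G'$. The function $x\mapsto\Psi(g_0g_1x)$ on $G'/(G'\cap\Gamma)$ is invariant under $G'_{(s)}$, because $\xi$ vanishes there. It therefore descends to $G'/G'_{(s)}$, and the resulting nilsequence is tame by \cite[App.~B]{Leng}. Thus $|\sum_{n\in I}f\psi_1|\gtrapprox B$ for some progression $I$ and some tame $\psi_1$ of step at most $s-1$.

If $s\ge2$, expand $\1_I$ in linear phases at a cost of $O(\log B)$. Absorbing a phase into $\psi_1$, we return to the starting point with a smaller step. After boundedly many rounds we reach $s=1$, when $\psi_1$ is constant. Then $|\sum_{n\in I}f(n)|\gtrapprox B$ for a progression $I$ of common difference $\lessapprox1$. After smoothing the ends of $I$, this contradicts Lemma~\ref{lem:major} with $a=\1_\cA/\langle\1_\cA\rangle$. \qed

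\section{Correlations with a quadratic form}\label{sec:corr}

\subsection{Set-up}
We return to Theorem~\ref{thm:analytic}, and attach a subscript $i$ to the objects of \S\ref{sec:weights} for $K_i$. In sums over $\xx$ we abbreviate $F_i(\lambda_i(\xx))$ to $F_i$, and likewise for $F_i^\sharp$ and $T_i=1*t_i^\sharp$.

After a change of basis of $\ZZ^2$ we may assume that $x_0x_1$ is coprime to $\cF$. Choose non-zero smooth functions $W_0,W_1:\RR\to[0,1]$ such that $W_0(x_0)W_1(x_1)$ has compact support in $\fK\setminus\{\mathbf{0}\}$. Put
$$\cW(\xx)=\prod_{j=0,1}W_j(x_j/B)\1_{x_j\equiv a_j\bmod M},\qquad \cS=\sum_\xx\cW(\xx)\prod_{i=1}^rF_i^\sharp .$$
On the support of $\cW$, each $\lambda_i(\xx)$ generates an ideal in $\cR_i$.

Put $k=2(r-r_0)+3$. Let $c\in(0,1/10)$ be an exponent for which Proposition~\ref{prop:gowers} holds in the norm $U^{2^k}$ for all $i>r_0$, with cut-offs equal to $1$ on the relevant values of $\lambda_i(\xx)/B$. We now fix $c_0=c/2$. These Gowers norms are then smaller than any power of $1/y$.

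Call a function on ideals \emph{admissible} if it is supported on rough ideals and is $\ll(\tau\log B)^{O(1)}$ on ideals of norm at most $B^3$.

\begin{proposition}\label{prop:key}
Let $a$ be admissible on $K_1$, and put $\cU=(\1_{\cM_1}*a)\circ\lambda_1$. If $r_0=2$, let $t$ be admissible on $K_2$ and supported on ideals with $D(\fd)\le B^{1/2-\eta}$, and put $\cH=(1*t)\circ\lambda_2$. If $r_0=1$, put $\cH=\langle t\rangle=1$. Then
$$\sum_\xx\cW\,\cU\,\cH\prod_{1<i\le r_0}F_i^\sharp\prod_{i>r_0}F_i=\langle t\rangle\sum_\xx\cW\,\cU\prod_{i>1}F_i^\sharp+O(B^2y^{-1/3}).$$
If $r_0=2$, the indices $1$ and $2$ may be interchanged.
\end{proposition}

The proof needs two lemmas.

\subsection{Linear forms on lattices of large index}

\begin{lemma}\label{lem:lattice}
Fix $A,C\ge1$. Let $\phi_0,\dots,\phi_k$ be pairwise linearly independent binary linear forms with integer coefficients of size at most $y^C$. Let $g_0,\dots,g_k$ be $1$-bounded and supported on $[-CB,CB]$. For each $D\le B^{1-\eta}$ let $\Lambda_D$ be a lattice with $D\ZZ^2\subset\Lambda_D\subset\ZZ^2$, whose non-zero vectors in $\ker\phi_0$ have length at least $D/y^C$. Then
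$$\sum_{D\le B^{1-\eta}}\tau(D)^C\Big|\sum_{\vv\in\Lambda_D}\prod_{j=0}^kg_j(\phi_j(\vv))\Big|\ll B^2\Big(y^{-A}+y^{O(1)}\|g_0\|_{U^{2^k}}^{1/2^k}\Big).$$
\end{lemma}

\begin{proof}
Let $S_D$ be the inner sum. For $j\ge1$ let $\vv_j$ be a primitive vector in $\ker\phi_j$, and put $c_j=\phi_0(\vv_j)\ne0$. Let $R$ be an integer of size a large power of $y$, and put $E_0=B/(Ry^{2C})$. For $E\le E_0$ define
$$\Box_E(m)=\EE_{h^0,h^1\in[R]^k}\prod_{\omega\in\{0,1\}^k}\mathcal{C}^{|\omega|}g_0\Big(m+E\sum_{j=1}^kc_jh_j^{\omega_j}\Big).$$
This lies in $[0,1]$ and vanishes unless $m\ll B$.

Suppose that $D\mid E$. Then we may shift $\vv$ in $S_D$ by $E\sum_jh_j\vv_j$ and average over $h\in[R]^k$. Only $|\vv|\ll y^CB$ contribute. For $j\ge1$ the factor $g_j$ does not depend on $h_j$. So $k$ applications of Cauchy--Schwarz bound the average over $h$ by $\Box_E(\phi_0(\vv))^{1/2^k}$. Each value of $\phi_0(\vv)$ occurs $O(y^{2C}B/D)$ times, whence
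$$S_D\ll y^{2C}\frac BD\sum_m\Box_E(m)^{1/2^k}.$$
Average this over the $\asymp E_0/D$ multiples $E\le E_0$ of $D$, and sum over $D$. Each $E$ then has weight at most $\tau(E)^{C+1}$. By H\"older's inequality,
\begin{equation}\label{eq:box}
\sum_D\tau(D)^C|S_D|\ll y^{2C+1}B^2\Big(\frac1{BE_0}\sum_{E\le E_0}\sum_m\Box_E(m)\Big)^{1/2^k}.
\end{equation}

For all but a proportion $O(1/R)$ of the pairs $(h^0,h^1)$, the $2^k$ slopes $s_\omega=\sum_jc_jh_j^{\omega_j}$ are distinct. Fix such a pair and work modulo a prime $\asymp B$, large enough to prevent wrap-around. The $2^k+1$ forms $E$ and $m+s_\omega E$ are pairwise independent. The generalised von Neumann inequality therefore bounds the sum over $m$ and $E$ by $O(B^2\|g_0\|_{U^{2^k}})$. So the bracket in \eqref{eq:box} is
$$\ll R^{-1}+Ry^{2C}\|g_0\|_{U^{2^k}},$$
and it remains to take $R$ to be a large enough power of $y$.
\end{proof}

\subsection{Using a small prime factor}
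Put $\cG=x_0x_1\cF/\Nm_{K_1/\QQ}\lambda_1$. Call a pair $\sigma,\sigma'$ of non-singular integer $2\times2$ matrices \emph{separated} if their entries are $O(y)$ and the forms $\cG\circ\sigma$ and $\cG\circ\sigma'$ are coprime.

\begin{lemma}\label{lem:CS}
Let $\Phi$ be supported on the support of $\cW$, with $\sum|\Phi|^2\ll B^2(\log B)^{O(1)}$. Suppose that
\begin{equation}\label{eq:sep}
\sum_{\vv\in\ZZ^2}\Phi(\sigma\vv)\overline{\Phi(\sigma'\vv)}\ll B^2y^{-3}
\end{equation}
for every separated pair. Then $\sum_\xx\cU\Phi\ll B^2y^{-1/3}$.
\end{lemma}

\begin{proof}
View $\Phi$ as a function on $\OO_{K_1}$ through $\lambda_1$, extended by zero. For each prime in $\cQ_1$ choose a generator $\beta$ with $|\beta|\asymp|\Nm\beta|^{1/2}$. With $a'=\1_{\cM_1'}*a$ we have
$$\sum_\xx\cU\Phi=\sum_\alpha a'(\alpha)\sum_\beta\Phi(\alpha\beta).$$
Let $S_Y$ be the part with $Y^2\le|\Nm\beta|<4Y^2$, where $y^{1/2}\le Y\le y$. Here $|\alpha|\ll B/Y$, so Cauchy--Schwarz gives
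$$|S_Y|^2\ll\frac{B^2}{Y^2}(\log B)^{O(1)}\sum_{\beta,\beta'}\Big|\sum_\alpha\Phi(\alpha\beta)\overline{\Phi(\alpha\beta')}\Big|.$$
The $\alpha$ with $\alpha\beta,\alpha\beta'\in\lambda_1(\ZZ^2)$ form a lattice of bounded index. Choosing a basis of it writes the inner sum in the form \eqref{eq:sep}, with matrices whose entries are $O(y)$.

Let $\nu\mapsto\tilde\nu$ denote the conjugation of $K_1$. In the coordinate $\nu/\tilde\nu$ on $\PP^1$, multiplication by $\beta$ is scaling by $\beta/\tilde\beta$. The zeros of $\cG$ avoid $0$ and $\infty$, since $\cG$ is coprime to $\Nm\lambda_1$. So the pair of matrices is separated unless $\beta\tilde\beta'/(\tilde\beta\beta')$ lies in a fixed finite set. The ratio $\beta'/\tilde\beta'$ determines the primitive element $\beta'$ up to sign, so each $\beta$ has $O(1)$ exceptional partners. The exceptional pairs thus contribute
$$\ll\sum_{\alpha,\beta}|\Phi(\alpha\beta)|^2\ll B^2(\log B)^{O(1)}$$
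to the sum over $\beta,\beta'$. The others contribute $O(Y^4B^2y^{-3})$. Hence $|S_Y|^2\ll B^4(\log B)^{O(1)}/y$, and we sum over dyadic $Y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
By Lemma~\ref{lem:trunc} we may exchange any $F_i^\sharp$ with $T_i$ at a cost of $O(B^2z^{-1/2})$.

\subsubsection*{Replacing the linear weights by their models}
By telescoping, it suffices to bound $\sum\cU\Phi$ for
$$\Phi=\cW\,T_2\,\cH\prod_{i>r_0}g_i(\lambda_i(\xx)),$$
with $T_2$ omitted if $r_0=1$. Each $g_i$ is a smooth cut-off times $F_i$, $F_i^\sharp$ or $F_i-F_i^\sharp$, and the last case occurs once. We verify \eqref{eq:sep}.

Apart from the factors $T_2\cH$, the summand in \eqref{eq:sep} is a product of $k+1$ functions of pairwise independent linear forms in $\vv$. Each is $O(\log B)$. Let $\phi_0$ be one of the two forms carrying $F_i-F_i^\sharp$. If $r_0=1$, Lemma~\ref{lem:lattice} applies with $D=1$ and gives \eqref{eq:sep}.

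If $r_0=2$, then $T_2\cH=(1*t_2^\sharp*t)\circ\lambda_2$, because $t_2^\sharp$ and $t$ are supported on coprime ideals. Expanding both copies restricts $\vv$ to lattices
$$\Lambda=\{\vv:\ \fn\mid\lambda_2(\sigma\vv),\ \fn'\mid\lambda_2(\sigma'\vv)\}\supset D\ZZ^2,$$
where
$$D=\operatorname{lcm}(D(\fn),D(\fn'))\le Z^2B^{1-2\eta}\le B^{1-\eta}.$$
The total weight attached to a given $D$ is $\ll(\tau(D)\log B)^{O(1)}$. Let $\vv_0$ be primitive in $\ker\phi_0$. If $j\vv_0\in\Lambda$, then $D$ divides $j\Nm\lambda_2(\sigma\vv_0)\Nm\lambda_2(\sigma'\vv_0)$. These norms are non-zero and of size $y^{O(1)}$, so $j=0$ or $|j|\ge D/y^{O(1)}$. Apply Lemma~\ref{lem:lattice}, taking for each $D$ the lattice with the largest sum. Together with Proposition~\ref{prop:gowers} this gives \eqref{eq:sep}.

\subsubsection*{Replacing $\cH$ by its mean}
Let $r_0=2$. Put $T=\prod_{i>1}T_i$ and $\cH_0=\cH-\langle t\rangle$. It remains to verify \eqref{eq:sep} for $\Phi=\cW T\cH_0$.

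Expand all the divisor sums. There are at most $B^{1-2\eta+o(1)}$ terms, with coefficients $B^{o(1)}$. Each is the sum of a smooth weight over $O(1)$ cosets of a lattice, and equals the corresponding integral up to $O(B^{1+o(1)})$. So the sum in \eqref{eq:sep} is $O(B^{2-\eta})$ plus $O(B^2)$ times the mean over $\vv\in\widehat\ZZ^2$ of its periodic part.

The factors $T$ and the congruences modulo $M$ involve only primes below $z$, while $\cH_0$ involves only primes $p\ge z$. The mean therefore factorises. The small primes contribute $y^{O(1)}$, since $\sigma$ and $\sigma'$ have determinant $O(y^2)$.

No prime $p\ge z$ divides $\det\sigma$, $\det\sigma'$, the index of $\lambda_2(\ZZ^2)$ in $\OO_{K_2}$, or the resultant of $\Nm\lambda_2\circ\sigma$ and $\Nm\lambda_2\circ\sigma'$. Hence the large primes contribute
$$\sum_{\fd,\fd'}t(\fd)\overline{t(\fd')}\Big(\operatorname{Prob}\big(\fd\mid\lambda_2(\sigma\vv),\ \fd'\mid\lambda_2(\sigma'\vv)\big)-\frac1{\Nm\fd\Nm\fd'}\Big).$$
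The terms with coprime norms vanish. If $p$ divides both norms, then the two divisibilities force $p\mid\vv$. The probability that some $p\ge z$ divides $\vv$ is $O(1/z)$, and the moments of $(1*|t|)\circ\lambda_2$ are $(\log B)^{O(1)}$. By H\"older's inequality the remaining terms contribute $O(z^{-1/2}(\log B)^{O(1)})$. This is smaller than any power of $1/y$, so \eqref{eq:sep} holds. \qed

\subsection{The main term}

\begin{lemma}\label{lem:mainterm}
Let $a$ be admissible and supported on ideals in $\cR_1$ of norm at most $z^2B^{2-\eta}$. Then
$$\sum_\xx\cW\,(\1_{\cM_1}*a*b_1)(\lambda_1(\xx))\prod_{i>1}F_i^\sharp=\langle a\rangle\cS+O(B^2z^{-1/2}).$$
If $r_0=2$, the indices $1$ and $2$ may be interchanged.
\end{lemma}

\begin{proof}
On both sides replace $F_i^\sharp$ by $T_i$ for $i>1$, and expand. This gives $Z^{O(1)}$ terms. In each of them the conditions on $\nu=\lambda_1(\xx)$, including $\nu\in\lambda_1(\ba+M\ZZ^2)$, are periodic modulo an integer of size $Z^{O(1)}$ with prime factors below $z$. Apply Lemma~\ref{lem:major} to each term.
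\end{proof}

\begin{lemma}\label{lem:S}
We have $\cS\gg B^2\prod_{i=1}^r(\log z)^{\delta_i}$.
\end{lemma}

\begin{proof}
Let $w$ be a large constant, exceeding the primes which divide $M$ or the discriminant of $\cF$. Consider tuples of ideals $\fm_i\in\cM_i$ all of whose prime factors have norm greater than $w$, with weight $\prod_i(\Nm\fm_i)^{-1}$. By Lemma~\ref{lem:harmonic} their total weight is $\asymp\prod_i(\log z/\log w)^{\delta_i}$, with constants independent of $w$. Discard the tuples in which two norms have a common factor, and those for which the sum of $1/p$ over $p\mid\prod_i\Nm\fm_i$ exceeds $1$. By the upper bound in the same lemma, this removes a proportion $O(\sum_{p>w}p^{-2})$ of the weight. Fix $w$ so that at least half of the weight remains.

For a remaining tuple, restrict $\xx$ to a square of side $\asymp B$ on which the smooth part of $\cW$ is $\gg1$, and impose the following conditions.
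\begin{itemize}
\item We have $\xx\equiv\ba\bmod M$, and $p\nmid\cF(\xx)$ for $p\le w$. This has positive density, as $\cF(\ba)\equiv1\bmod M$ and $\cF$ has no fixed prime divisor.
\item If $\fp\mid\fm_i$ has norm $p$, then $p\nmid\xx$ and $\fp$ divides $\lambda_i(\xx)$ exactly once. This has density $(1-1/p)^2/p$ and implies $p\,\|\,\cF(\xx)$.
\item For all other $p<z$ we have $p\nmid\cF(\xx)$.
\end{itemize}
Then each $\lambda_i(\xx)/\fm_i$ is rough, so $\prod_iF_i^\sharp\asymp(\log z)^r$. The form $\cF$ has $r$ irreducible factors and $z=B^{o(1)}$. So the fundamental lemma of the sieve gives $\gg B^2(\log z)^{-r}\prod_i(\Nm\fm_i)^{-1}$ such $\xx$. Different tuples give different $\xx$, and summing completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:analytic}}\label{sec:sieve}

\subsection{One quadratic form}
Let $r_0=1$. Proposition~\ref{prop:key} and Lemmas~\ref{lem:mainterm} and~\ref{lem:S} give
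$$\sum_\xx\cW\prod_{i=1}^rF_i\sim\cS\gg B^2\prod_{i=1}^r(\log z)^{\delta_i}.$$
The summand is supported on the $\xx$ counted in the theorem. Dividing by the pointwise bounds \eqref{eq:sup} proves the result.

\subsection{The half-dimensional sieve}
From now on $r_0=2$. For $j\in\{1,2\}$ let $K_j'/K_j$ be the quadratic extension fixed by the given subgroup of $C_j$. Let $\varpi_j$ be the function of Lemma~\ref{lem:landau} for this extension. Call a prime of $K_j$ \emph{bad} if it is inert in $K_j'$ and lies above a prime $p\in[z,B^{1/3})$. Let $\rho_j$ be the indicator function of the ideals with no bad prime factor. Put $\kappa=(\log z/\log B)^{1/2}$.

We sieve by the events that some bad prime above $p$ divides the ideal. By Chebotarev's theorem their densities $g(p)=1-\prod_{\fp\mid p,\ \fp\text{ bad}}(1-1/\Nm\fp)$ define a sieve of dimension $1/2$, with $\prod_p(1-g(p))\sim\sqrt3\,\kappa$.

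We use Iwaniec's half-dimensional sieve \cite[Thm.~11.13 and Ch.~14]{FI}. For fixed $s>1$ it provides $1$-bounded upper and lower bound weights, supported on squarefree $m\le B^{s/3}$. Their sums against $g$ are respectively at most and at least $(\phi^\pm(s)+o(1))\prod_p(1-g(p))$. The continuous functions $\phi^\pm$ are determined by
$$\sqrt s\,\phi^+(s)=2A_0\quad(0<s\le2),\qquad\phi^-(1)=0,\qquad\big(\sqrt s\,\phi^\pm(s)\big)'=\frac{\phi^\mp(s-1)}{2\sqrt s},$$
where the last equation holds for $s>2$ with the upper signs and for $s>1$ with the lower signs. Integrating gives
$$\sqrt s\,\phi^-(s)=2A_0\arsinh\sqrt{s-1}\quad(1\le s\le3),\qquad\sqrt3\,\phi^+(3)=(2+I)A_0,$$
where
$$I=\int_0^1\frac{\arsinh\sqrt v}{\sqrt{(v+1)(v+2)}}\,dv .$$

By inclusion--exclusion, the event attached to $m$ is a signed sum of conditions $\fd\mid\fn$, with $\fd$ squarefree and $D(\fd)=m$. Take $s=3/2-12\eta$. We obtain admissible functions $t_j^\pm$, supported on $D(\fd)\le B^{1/2-4\eta}$, such that $\theta_j^\pm=1*t_j^\pm$ satisfy $\theta_j^-\le\rho_j\le\theta_j^+$. Since $2\arsinh(1/\sqrt2)=\log(2+\sqrt3)$, for large $B$ we have
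\begin{equation}\label{eq:t}
0\le\langle t_j^+\rangle\le(2\sqrt2+O(\eta))A_0\kappa,\qquad\langle t_j^-\rangle\ge\big(\sqrt2\log(2+\sqrt3)-O(\eta)\big)A_0\kappa .
\end{equation}
Here and below the constants in $O(\eta)$ are absolute.

Let $B^{2-4\eta}\le x\le B^2$. Lemma~\ref{lem:landau} gives
\begin{equation}\label{eq:mean1}
\frac1x\sum_{\Nm\fn\le x}\varpi_j(\fn)b_j^\sharp(\fn)=(\sqrt2+O(\eta))A_0\kappa .
\end{equation}
To bound the mean of $\rho_j$, use the upper bound weights with $s=3-9\eta$. These involve ideals $\fd$ of norm at most $B^{2-6\eta}$. By \eqref{eq:rough}, the sum of $b_j^\sharp$ over the multiples of such a $\fd$ of norm at most $x$ is $(1+O(e^{-c\sqrt{\log B}}))x/\Nm\fd$. Subtracting \eqref{eq:mean1}, we get
\begin{equation}\label{eq:mean2}
\frac1x\sum_{\Nm\fn\le x}(\rho_j-\varpi_j)(\fn)b_j^\sharp(\fn)\le(2+I-\sqrt2+O(\eta))A_0\kappa .
\end{equation}

\subsection{Two quadratic forms}
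Let $\cA_j'$ be the set of rough ideals in $\cR_j$ of norm at most $B^\eta$ whose prime factors lie in $\cP_j$ and are inert in $K_j'$. Let $e_j$ be the convolution of $\1_{\cA_j'}$ with the restriction of $b_j$ to norms in $(B^\eta,B^{2\eta}]$. It is supported on rough ideals in $\cR_j$ of norm at most $B^{3\eta}$. Lemmas~\ref{lem:SW} and~\ref{lem:harmonic} give
\begin{equation}\label{eq:e}
\langle e_j\rangle\sim\eta\,\langle\1_{\cA_j'}\rangle\log B\gg(\log B)\Big(\frac{\log B}{\log z}\Big)^{\delta_j-1/2}.
\end{equation}
For functions $u,u_1,u_2$ on ideals, define
$$G_j[u]=\big(\1_{\cM_j}*e_j*(ub_j^\sharp)\big)\circ\lambda_j,\qquad\cB(u_1,u_2)=\sum_\xx\cW\,G_1[u_1]\,G_2[u_2]\prod_{i>2}F_i .$$
The form $\cB$ is a sum of products $u_1(\fn_1)u_2(\fn_2)$ with non-negative coefficients. We have $0\le\varpi_j\le\rho_j$, so pointwise
$$\varpi_1\varpi_2=\varpi_1\rho_2-\varpi_1(\rho_2-\varpi_2)\ge\varpi_1\theta_2^--\theta_1^+(\rho_2-\varpi_2).$$
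Therefore
\begin{equation}\label{eq:vector}
\cB(\varpi_1,\varpi_2)\ge\cB(\varpi_1,\theta_2^-)-\cB(\theta_1^+,\rho_2-\varpi_2).
\end{equation}

We evaluate the two terms on the right. Let $0\le u\le1$ and $t=t_2^\pm$. Since $e_2$ is supported on rough ideals in $\cR_2$, we have
$$G_2[1*t]=F_2^\sharp\cdot(1*e_2*t)\circ\lambda_2 .$$
The function $e_2*t$ is admissible and supported on $D(\fd)\le B^{1/2-\eta}$. So Proposition~\ref{prop:key} gives
$$\cB(u,1*t)=\langle e_2\rangle\langle t\rangle\sum_\xx\cW\,G_1[u]\prod_{i>1}F_i^\sharp+O(B^2y^{-1/3}).$$
Let $a^\pm$ be the restriction of $\1_{\cA_1'}*(ub_1^\sharp)$ to norms in $[z^{\mp2}B^{2-2\eta},z^{\pm2}B^{2-\eta}]$. On the support of $\cW$ we have $|\Nm\lambda_1(\xx)|\asymp B^2$, and hence
$$(\1_{\cM_1}*a^-*b_1)\circ\lambda_1\le G_1[u]\le(\1_{\cM_1}*a^+*b_1)\circ\lambda_1 .$$
By Lemma~\ref{lem:mainterm}, the last sum over $\xx$ lies between $\langle a^-\rangle\cS$ and $\langle a^+\rangle\cS$, up to $O(B^2z^{-1/2})$.

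Suppose that the mean of $ub_1^\sharp$ up to $x$ lies between $\mu^-\kappa$ and $\mu^+\kappa$ for all $x\in[B^{2-4\eta},B^2]$. Then partial summation and \eqref{eq:e} give
$$\langle a^-\rangle\ge(\mu^--o(1))\kappa\langle e_1\rangle,\qquad\langle a^+\rangle\le(\mu^++o(1))\kappa\langle e_1\rangle .$$
All of this also holds with the indices interchanged. The error terms are negligible by Lemma~\ref{lem:S}. Inserting \eqref{eq:t}, \eqref{eq:mean1} and \eqref{eq:mean2} into \eqref{eq:vector}, we obtain
\begin{align*}
\frac{\cB(\varpi_1,\varpi_2)}{A_0^2\kappa^2\langle e_1\rangle\langle e_2\rangle\cS}
&\ge\sqrt2\cdot\sqrt2\log(2+\sqrt3)-2\sqrt2\,(2+I-\sqrt2)-O(\eta)\\
&=2\big(2+\log(2+\sqrt3)-\sqrt2\,(2+I)\big)-O(\eta).
\end{align*}
Since $\arsinh\sqrt v\le\sqrt v$, Cauchy--Schwarz gives
$$I^2\le\int_0^1\frac{v\,dv}{(v+1)(v+2)}=\log\frac98 ,$$
so $I<0.3433$. Thus
\begin{equation}\label{eq:numerical}
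\sqrt2\,(2+I)<3.314<3.316<2+\log(2+\sqrt3).
\end{equation}
We fix $\eta$ small enough for the lower bound to be positive. By \eqref{eq:e} and Lemma~\ref{lem:S},
$$\cB(\varpi_1,\varpi_2)\gg B^2\prod_{j=1,2}(\log B)^{\delta_j}(\log z)\prod_{i>2}(\log z)^{\delta_i}.$$

If $G_j[\varpi_j](\xx)\ne0$, then all prime factors of $\lambda_j(\xx)$ lie in $\cP_j$. Moreover $G_j[\varpi_j]\ll\log B\log z$. Indeed, the factors from $\cM_j$ and $\cA_j'$ are determined by $\lambda_j(\xx)$, and there are $O(1)$ choices for the factor from the support of $b_j$. Dividing by these bounds, and by \eqref{eq:sup} for $i>2$, completes the proof. \qed

\section{Families of varieties over $\PP^1$}\label{sec:geometry}

\subsection{Detectors}
Choose coordinates so that the fibre over $(1:0)$ is smooth. List the closed points below the non-pseudo-split fibres as $(\alpha_i:1)$, and put $K_i=\QQ(\alpha_i)$. If none of them is quadratic, add to the list a quadratic point with smooth fibre.

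Let $L_i/K_i$ be a finite Galois extension over which all geometric components of the $i$th fibre are defined. Let $C_i$ consist of the elements fixing a component of multiplicity $1$. If such components exist then $1\in C_i$, and $\sum_i(1-\delta_i)=\Delta(\pi)$. In case (ii) of Theorem~\ref{thm:main} we take $L_1$ and $L_2$ to contain the given quadratic extensions. Then $C_1$ and $C_2$ each contain a subgroup of index $2$.

We use the following result of Loughran and Matthiesen \cite[Lem.~6.4 and its proof]{LM}. It is obtained by checking that the fibre is split modulo $p$, and then applying the Lang--Weil estimates and Hensel's lemma.

\begin{lemma}\label{lem:detector}
There is a finite set of primes $S_0$ with the following property. Let $p\notin S_0$ and let $\xx\in\QQ^2\setminus\{\mathbf 0\}$ be $p$-integral. Suppose that, for each $i$, every prime of $K_i$ above $p$ which divides $x_0-\alpha_ix_1$ lies in $\cP_i$. Then the fibre over $(x_0:x_1)$ has a $\QQ_p$-point.
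\end{lemma}

The lemma is stated in \cite{LM} for primitive vectors, but dividing $\xx$ by its content preserves the hypothesis.

\subsection{Proof of Theorem \ref{thm:main}}
The upper bound is \eqref{eq:LS}. For the lower bound, arrange that the smooth everywhere locally soluble fibre lies over $(1:0)$. This changes heights by a bounded factor. Let $M$ be divisible by the relevant conductors, by the denominators of the $\alpha_i$, and by a high power of each prime in $S_0$. Apply Theorem~\ref{thm:analytic} with
$$\lambda_i(\xx)=x_0-M\alpha_ix_1,\qquad\ba=(1,0),$$
and with $\fK$ a small neighbourhood of $(1,0)$. Its hypotheses hold because $\lambda_i(\ba)=1$.

We obtain $\gg B^2/(\log B)^{\Delta(\pi)}$ vectors $\xx$. For each of them the fibre over $(x_0:Mx_1)$ is soluble at the primes outside $S_0$, by Lemma~\ref{lem:detector}. It is soluble at $S_0$ and at infinity by the implicit function theorem, since the point is close to $(1:0)$ at these places.

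Sort the vectors by $m=\gcd(x_0,x_1)$, and use \eqref{eq:LS} for $m>m_0$. For some constant $C$ this gives
$$\frac{B^2}{(\log B)^{\Delta(\pi)}}\ll\sum_{m\ge1}\Nloc(\pi,CB/m)\le m_0\Nloc(\pi,CB)+O\Big(\frac{B^2}{m_0(\log B)^{\Delta(\pi)}}+B^{3/2}\Big).$$
Taking $m_0$ to be a large constant proves the theorem, and with it Corollary~\ref{cor:conic}. \qed

\subsection{Proof of Theorem \ref{thm:BM}}
The reduction to Theorem~\ref{thm:analytic} is the usual fibration argument. Take each $L_i/K_i$ to be a quadratic extension which splits the $i$th fibre, with character $\chi_i$. Write $t=x_0/x_1$.

Let $(P_v)\in V(\mathbf A_\QQ)^{\Br}$, and let $S$ be a finite set of places at which we wish to approximate. We may assume that $S$ contains $\infty$, the set $S_0$ and the primes ramified in the $L_i$. We may also assume that $\prod_i\Nm(x_0-\alpha_ix_1)$ is integral and separable modulo each $p\notin S$.

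Apply Harari's formal lemma \cite[Thm.~13.4.3]{CTS} to the classes $\operatorname{Cor}_{K_i/\QQ}(\chi_i,t-\alpha_i)$. After enlarging $S$ and moving the $P_v$ slightly, we may assume the following. For $v\in S$ the point $P_v$ lies on a smooth fibre, over some $t_v\ne\infty$ which is not a root of $\prod_i\Nm(t-\alpha_i)$, and
$$\sum_{v\in S}\ \sum_{w\mid v}\operatorname{inv}_w(\chi_i,t_v-\alpha_i)=0\qquad\text{for all }i.$$

By strong approximation, choose $\xx^*\in\ZZ[1/S]^2$ close to $(t_v,1)$ at the finite places of $S$, and in a narrow cone around $(t_\infty,1)$. Put $\nu_i=x_0^*-\alpha_ix_1^*$, and let $\fn_i$ be the prime-to-$S$ part of $(\nu_i)$. Global reciprocity gives $\chi_i(\fn_i)=1$.

Let $M$ be a high power of the product of the primes in $S$. Choose a prime $\fc_i$ of degree one in the ray class of $\fn_i$ modulo $M\infty$, with the $\fc_i$ lying above distinct primes outside $S$. Then $\fc_i$ splits in $L_i$, and $\fc_i=\beta_i\fn_i$ with $\beta_i\equiv1\bmod M$ totally positive. Define
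\begin{gather*}
\Lambda_0=\ZZ\xx^*+M\ZZ^2,\qquad\Lambda=\{\xx\in\Lambda_0:\ \fc_i\mid x_0-\alpha_ix_1\text{ for all }i\},\\
\lambda_i(\xx)=\frac{x_0-\alpha_ix_1}{\beta_i\nu_i}.
\end{gather*}

We check the hypotheses of Theorem~\ref{thm:analytic} on $\Lambda\cong\ZZ^2$, now with $C_i=\{1\}$. For $M$ large the $\lambda_i$ are integral on $\Lambda$. They are totally positive near $\xx^*$, as $\lambda_i(\xx^*)=\beta_i^{-1}$. The index of $\Lambda$ in $\Lambda_0$ is prime to $M$, so there is $\ba\in\Lambda$ with $\ba\equiv\xx^*\bmod M\Lambda_0$. Then $\lambda_i(\ba)\equiv1\bmod M$. In particular no prime in $S$ is a fixed divisor of $\cF$. If $p=\Nm\fc_i$, separability gives a vector in $\Lambda$ at which $p$ divides $\prod_j\Nm(x_0-\alpha_jx_1)$ exactly once, and there $p\nmid\cF$. For any other $p$ we have $\Lambda\otimes\ZZ_p=\ZZ_p^2$, and $\cF(1,0)$ is a unit at $p$.

The theorem yields $\xx\in(1+M\ZZ)\xx^*+M^2\ZZ^2$, in a narrow cone around $\xx^*$, such that every prime outside $S$ dividing $x_0-\alpha_ix_1$ splits in $L_i$. Thus $x_0/x_1$ is close to $t_v$ for each $v\in S$. The fibre over it is a smooth conic with local points close to the $P_v$ for $v\in S$. It is soluble at all other places by Lemma~\ref{lem:detector}. The Hasse principle and weak approximation for conics give a rational point close to $(P_v)_{v\in S}$. \qed

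\begin{thebibliography}{99}

\bibitem{AW} N.~Achenjang and K.~Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bibitem{BMS} T.~D. Browning, L.~Matthiesen and A.~N. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

\bibitem{BF} J.~Br\"udern and \'E.~Fouvry, \emph{Lagrange's four squares theorem with almost prime variables}, J. reine angew. Math. \textbf{454} (1994), 59--96.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{FH} N.~Frantzikinakis and B.~Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.

\bibitem{FI} J.~Friedlander and H.~Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

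\bibitem{GS} B.~Green and M.~Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{Iw72} H.~Iwaniec, \emph{Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form}, Acta Arith. \textbf{21} (1972), 203--234.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Leng} J.~Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{LM} D.~Loughran and L.~Matthiesen, \emph{Frobenian multiplicative functions and rational points in fibrations}, arXiv:1904.12845.

\bibitem{LS16} D.~Loughran and A.~Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. \textbf{26} (2016), 1449--1482.

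\bibitem{Ser90} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\Br_2(\QQ(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris \textbf{311} (1990), 397--402.

\bibitem{Sof16} E.~Sofos, \emph{Serre's problem on the density of isotropic fibres in conic bundles}, Proc. London Math. Soc. \textbf{113} (2016), 261--288.

\bibitem{Sof26} E.~Sofos, \emph{Serre's problem on statistics of Brauer symbols}, arXiv:2609.13142.

\bibitem{Ten} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
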